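\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\newcommand{\mb}{\mathbf}
\newcommand{\mc}{\mathcal}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\range}{rg}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title[]{Co-Dimension One Stable Blowup for the Quadratic Wave Equation in All Supercritical Dimensions and Across the Cauchy Horizon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The quadratic wave equation has an explicit non-trivial self-similar blowup solution in every energy supercritical dimension $d\geq7$. We prove that it is co-dimension one stable in all of these dimensions, without symmetry or support assumptions, and on the whole spacetime. The perturbed solution blows up at a single point, exists up to the Cauchy horizon, and has a unique global weak continuation that stays close to the self-similar solution. For $d\geq9$ the continuation is unique locally in time as well, whereas for $d=7,8$ it is not. The main step is the solution of the spectral problem for all dimensions and all angular momenta, by a method that does not require the unstable eigenvalue to be known.
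\end{abstract}
\maketitle

\section{Introduction}
We consider real-valued solutions of
\begin{equation}\label{qwe}
\Box u=u^2,\qquad \Box:=\partial_t^2-\Delta_x,\quad x\in\R^d.
\end{equation}
The equation is invariant under $u\mapsto\rho^2u(\rho\,\cdot)$ and is energy supercritical for $d\geq7$. In these dimensions Csobo, Glogi\'c and Sch\"orkhuber \cite{CGS} discovered the self-similar solution
\[
u^*(t,x)=\frac{24c(c+1)t^2}{(ct^2+|x|^2)^2}-\frac{12b}{ct^2+|x|^2},\qquad b:=\frac{\sqrt{6(d-1)(d-6)}}{15},\quad c:=b+\frac{d-6}5 .
\]
In their notation, $c_1=24c(c+1)-12bc$, $c_2=12b$ and $c_3=c$. The solution is smooth away from the origin. Writing $\Lambda_a$ for the Lorentz boost with rapidity $a\in\R^d$, we obtain the family
\[
u_a^*:=u^*\circ\Lambda_a,\qquad u^*_{T,x_0,a}(t,x):=u_a^*(t-T,x-x_0).
\]

Its conditional stability is known in two cases. For $d=9$ it was proved in \cite{CGS}, without symmetry, inside the backward light cone of the singularity. For $d=7$, Chen, Donninger, Glogi\'c, McNulty and Sch\"orkhuber \cite{CDGMS} proved it for radial perturbations supported in a small ball, in the regions $\{0\leq t<T+\kappa|x|\}$ with $\kappa<1$ fixed. Both proofs depend on the fact that in these two dimensions the unstable mode is known in closed form. They leave open the other dimensions, non-radial perturbations for $d=7$, and the behavior at and beyond the Cauchy horizon $\{t-T=|x-x_0|\}$. We treat all three questions.

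\subsection{Statement of the Main Results}
We write $u[t]:=(u(t,\cdot),\partial_tu(t,\cdot))$ and $\mc H^k(A):=H^k(A)\times H^{k-1}(A)$, and $\B_R$ is the open ball of radius $R$ in $\R^d$. Perturbations $\mb f=(f_1,f_2)$ are taken from the real Banach space $\mc D$ with norm
\[
\|\mb f\|_{\mc D}:=\|\mb f\|_{\mc H^{d+2}(\B_2)}+\sup_{\rho\geq1}\big\|\big(\rho^2f_1(\rho\,\cdot),\rho^3f_2(\rho\,\cdot)\big)\big\|_{\mc H^{d+2}(\{1<|x|<2\})}.
\]
Thus $\mb f$ need not decay faster than the blowup data themselves. We set
\[
\Omega_{T,x_0}:=\{0\leq t<T+|x-x_0|\},\qquad \varrho:=|(t-T,x-x_0)|,\qquad \m(\rho):=\min\{\rho,1\}^\omega .
\]

\begin{theorem}\label{main}
Let $d\geq7$. There exist $\delta,\delta_1,C,\omega>0$ with $2C\delta\leq\delta_1$, a radial pair $\mb Y\in C_c^\infty(\R^d)^2$, and a $C^1$ map $\mb f\mapsto(\alpha,T,x_0,a)$, defined for $\|\mb f\|_{\mc D}<\delta$ and satisfying $|\alpha|+|T-1|+|x_0|+|a|\leq C\|\mb f\|_{\mc D}$, such that the following holds.
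\begin{enumerate}
\item Equation \eqref{qwe} with data
\begin{equation}\label{data}
u[0]=u^*_{1,0,0}[0]+\mb f+\alpha\mb Y
\end{equation}
has a unique classical solution in $\Omega_{T,x_0}$, which is smooth if $\mb f$ is. It extends to a weak solution on $(0,\infty)\times\R^d$ that is continuous away from $(T,x_0)$, and
\begin{equation}\label{est}
|u-u^*_{T,x_0,a}|\leq C\|\mb f\|_{\mc D}\,\varrho^{-2}\m(\varrho)\qquad\text{on }\big([0,\infty)\times\R^d\big)\setminus\{(T,x_0)\}.
\end{equation}
\item If $Q\subset\R^{1+d}$ is bounded and open and $\overline Q$ does not meet $\{t=|x|\}$, then
\[
\big\|\rho^2(u-u^*_{T,x_0,a})\big((T,x_0)+\rho\,\cdot\big)\big\|_{H^{d+1}(Q)}\leq C_Q\|\mb f\|_{\mc D}\,\rho^\omega
\]
for all $\rho\in(0,1]$ for which the left-hand side is defined.
\item Given $\mb f$, there is no other choice of $(\alpha,T,x_0,a)$ within distance $\delta_1$ of $(0,1,0,0)$ for which the solution with data \eqref{data} exists for $0\leq t<T$ and satisfies $|u-u^*_{T,x_0,a}|\leq\delta_1\varrho^{-2}\m(\varrho)$ there.
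\end{enumerate}
\end{theorem}

For $t_1\in(0,\infty]$, an \emph{admissible continuation of length $t_1$} is a weak solution $\tilde u$ on $(0,T+t_1)\times\R^d$ that agrees with $u$ in $\Omega_{T,x_0}$ and satisfies $|\tilde u-u^*_{T,x_0,a}|\leq\delta_1\varrho^{-2}$.

\begin{theorem}\label{cont}
The constants in Theorem \ref{main} can be chosen so that the following holds.
\begin{enumerate}
\item If $t_1=\infty$, or if $d\geq9$, then $u$ is the only admissible continuation of length $t_1$.
\item If $d\in\{7,8\}$, there is a one-parameter family of pairwise distinct admissible continuations of length $1$.
\end{enumerate}
\end{theorem}

\begin{remark}
\textit{The stable manifold.} By uniqueness, $\alpha(\mb f+\beta\mb Y)=\alpha(\mb f)-\beta$ for small $\mb f$ and $\beta$. Hence $\alpha^{-1}(0)$ is a $C^1$ hypersurface in the space of data at $t=0$. The existence of such a manifold of physical data was anticipated in \cite{CGS}.
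\end{remark}

\begin{remark}
\textit{Comparison with \cite{CDGMS}.} If $\mb f$ is radial, uniqueness gives $x_0=a=0$. For $d=7$, part (2) of Theorem \ref{main} and the trace theorem then give the $H^6\times H^5$ convergence on hyperboloids stated in \cite[Theorem 1.1]{CDGMS}. Smallness is needed in $H^9\times H^8$ instead of $H^{10}\times H^9$, and the threshold does not depend on the region.
\end{remark}

\begin{remark}
\textit{The spectral problem.} We show that, apart from the symmetry eigenvalues $0$ and $1$, the linearization has exactly one eigenvalue $\lambda_*$ with $\Re\lambda_*\geq0$. This was supported by numerics in \cite{CGS,CDGMS}. We take the case $d=7$ with radial perturbations from \cite{CDGMS} and prove all others here. After the blowup, $\lambda_*$ produces the growth exponent $\lambda_*-(d-5)$, whose sign is responsible for the dichotomy in Theorem \ref{cont}.
\end{remark}

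\subsection{Further results and related problems}
Stability in regions approaching the Cauchy horizon was first obtained for wave maps by Biernat, Donninger and Sch\"orkhuber \cite{BDS}. Donninger and Ostermann \cite{DO} extended this to all dimensions and to the Yang--Mills equation, and asked whether the blowup can be continued beyond the horizon. Assuming suitable estimates on the backward light cone, Kadar and Kehrberger \cite{KK} reach the horizon for a large class of singularities and construct non-unique weak extensions across it, away from the singular point. The future stability of self-similar solutions, starting from regular data after the singularity, is studied for wave maps and the cubic equation in \cite{BD,SSW}. The use of the conformal inversion to relate the forward and backward problems appears in \cite{DZ,BD}. The idea that an unstable forward self-similar solution causes non-uniqueness is due to Jia and \v Sver\'ak \cite{JS}, for the Navier--Stokes equations.

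The established tool for spectral problems of our type is the quasi-solution method \cite{CDGH,CDG,GS,CGS,DM}. It excludes eigenvalues after the known ones have been removed by a supersymmetric transformation, which requires their eigenfunctions. We instead count the zeros of a characteristic function. It is defined by a continued fraction, as in Pincherle's theorem \cite{Gautschi} and in the numerical work of Bizo\'n and Chmaj \cite{BC}, and we control its tail by the classical technique of value regions \cite{LW}. Our setting in backward cones and the simultaneous adjustment of all parameters follow Ostermann \cite{O}. Near the horizon we use Klainerman's vector fields \cite{K}.

We do not prove the conjecture of \cite{CGS,CDGMS} that $u^*$ governs the threshold for blowup, and the regularity we assume is not optimal.

\subsection{Short overview of the paper}
Section \ref{sec:sim} introduces similarity coordinates, and Section \ref{sec:lin} solves the spectral problem. In Section \ref{sec:nl} we prove nonlinear stability in a wide backward cone. In Section \ref{sec:ext} we extend the solution to the rest of spacetime. Implicit constants may depend on $d$.

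\section{The Wave Equation in Similarity Coordinates}\label{sec:sim}
Fix $R:=40$ and an integer $k>d/2$, and put $\mc H:=\mc H^k(\B_R)$. The main theorems use $k=d+1$. For $t<T$ let
\[
\tau=\log\frac T{T-t},\qquad \xi=\frac{x-x_0}{T-t},\qquad \Psi(\tau)(\xi)=\big((T-t)^2u,\,(T-t)^3\partial_tu\big)(t,x).
\]
Then \eqref{qwe} becomes $\partial_\tau\Psi=\mb L_0\Psi+(0,\psi_1^2)$, where
\[
\mb L_0\mb f=\big(-\xi\cdot\nabla f_1-2f_1+f_2,\ \Delta f_1-\xi\cdot\nabla f_2-3f_2\big).
\]
The solution $u^*_{T,x_0,a}$ becomes the static solution $\mb U_a:=u_a^*[-1]$, whose first component we denote by $U_a$.

By finite speed of propagation, the free wave equation defines a strongly continuous semigroup $\mb S_0$ on $\mc H$, whose generator we also call $\mb L_0$. It satisfies
\begin{equation}\label{free}
\|\mb S_0(\tau)\|\lesssim e^{-\tau},
\end{equation}
cf.\ \cite{O}. Indeed, the pairs of polynomials of degrees less than $k$ and $k-1$ form an invariant subspace, on which the eigenvalues of $\mb L_0$ are $-2,-3,\dots,-k-1$. The quotient norm is equivalent to $(\|\nabla^kf_1\|_{L^2}^2+\|\nabla^{k-1}f_2\|_{L^2}^2)^{1/2}$, which decays like $e^{(d/2-2-k)\tau}$ by the local energy inequality. So the spectral radius of $\mb S_0(1)$ is at most $e^{-2}$.

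With $\Psi=\mb U_a+\Phi$ we obtain
\begin{equation}\label{evol}
\partial_\tau\Phi=\mb L\Phi+\mb N(a,\Phi),\qquad \mb N(a,\Phi):=\big(0,\,2(U_a-U_0)\phi_1+\phi_1^2\big),
\end{equation}
where $\mb L:=\mb L_0+\mb L'$ and $\mb L'\mb f:=(0,2U_0f_1)$. The operator $\mb L'$ is compact. We use the following standard result twice.

\begin{lemma}[{\cite[Section V.3]{EN}}]\label{qc}
Let $A$ be a compact perturbation of the generator of an exponentially decaying strongly continuous semigroup. Then the spectrum of $A$ in $\{\Re\lambda\geq0\}$ consists of finitely many eigenvalues of finite algebraic multiplicity. The semigroup generated by $A$ decays exponentially on the kernel of the associated Riesz projection.
\end{lemma}

\section{Linear Stability Analysis}\label{sec:lin}
\subsection{The Spectral Equation}
Let $Y_\ell$ be a homogeneous harmonic polynomial of degree $\ell$, and put $\nu:=\lambda+\ell$ and $\gamma:=\frac d2+\ell$. The function $w=|t|^{-2-\lambda}Y_\ell(\xi)g(|\xi|^2)$, $\xi=x/|t|$, solves $\Box w=2u^*w$ if and only if $\mc L_{\ell,\lambda}g=0$, where
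\[
\mc L_{\ell,\lambda}:=4y(1-y)\partial_y^2+\big(4\gamma-(4\nu+14)y\big)\partial_y-(\nu+2)(\nu+3)+\frac{48c(c+1)}{(c+y)^2}-\frac{24b}{c+y}.
\]
The singular points $0,1,-c,\infty$ are regular. The Frobenius indices are $\{0,1-\gamma\}$ at $y=0$ and $\{0,\frac{d-5}2-\lambda\}$ at $y=1$.

We call $\lambda$ an \emph{$\ell$-eigenvalue} if $\mc L_{\ell,\lambda}g=0$ has a non-trivial solution $g\in C^\infty[0,1]$. Such a $g$ is unique up to a factor. We call $\lambda$ \emph{simple} if
\begin{equation}\label{jordan}
\mc L_{\ell,\lambda}\tilde g+(\partial_\lambda\mc L_{\ell,\lambda})g=0
\end{equation}
has no solution $\tilde g\in C^\infty[0,1]$. By Frobenius theory, smooth solutions of both equations are analytic on $[0,1]$. Differentiating $u^*_{T,x_0,a}$ in $T$, $x_0$ and $a$ yields eigenvalues with $(\ell,\lambda)=(0,1)$, $(1,1)$ and $(1,0)$, respectively.

\begin{proposition}\label{spec}
Let $d\geq7$. There is $\lambda_*>2$ such that the $\ell$-eigenvalues with $\Re\lambda\geq0$ are exactly those with
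\[
(\ell,\lambda)\in\{(0,1),\ (0,\lambda_*),\ (1,0),\ (1,1)\},
\]
and they are simple. Moreover, $\lambda_*>d-5$ for $d\in\{7,8\}$, and $\lambda_*<d-5$ for $d\geq9$.
\end{proposition}

The proof occupies the next three subsections.

\subsection{A Characteristic Function}
We shall meet recurrences
\begin{equation}\label{rec}
R_nG_{n+1}=B_nG_n-P_nG_{n-1}\quad(n\geq0),\qquad G_{-1}=0.
\end{equation}
Their coefficients are quadratic polynomials in $(n,\lambda)$, and $R_n>0$ does not depend on $\lambda$. Moreover, $B_n/R_n\to1+\kappa$ and $P_n/R_n\to\kappa$ for some $0<|\kappa|<1$. The map $z\mapsto1+\kappa-\kappa/z$ is a contraction near its fixed point $1$. Hence, for $\lambda$ in any bounded set and $n$ large, the relation
\begin{equation}\label{cf}
X_n=B_n-\frac{R_nP_{n+1}}{X_{n+1}}
\end{equation}
has a unique solution with $X_n/R_n\to1$. It is holomorphic in $\lambda$, and the convergence is uniform. We use \eqref{cf} to define $X_n$ for smaller $n$ as long as the denominators do not vanish.

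\begin{lemma}\label{pincherle}
Suppose that $X_n(\lambda_0)\neq0$ for all $n\geq2$, and set $D:=B_0X_1-R_0P_1$. Then \eqref{rec} has a non-trivial exponentially decaying solution $G_n$ at $\lambda_0$ if and only if $D(\lambda_0)=0$. If in addition $G_n+\varepsilon\tilde G_n$ solves \eqref{rec} at $\lambda_0+\varepsilon$ modulo $\varepsilon^2$, with $\tilde G_n$ decaying exponentially, then $D'(\lambda_0)=0$.
\end{lemma}
\begin{proof}
Put $\Delta_n:=X_nG_n-P_nG_{n-1}$. For $n\geq1$ the $n$-th equation in \eqref{rec} is equivalent to $\Delta_n=(R_n/X_{n+1})\Delta_{n+1}$. Since $R_n/X_{n+1}\to1$, exponential decay forces $\Delta_n=0$ for all $n\geq1$. Now $\Delta_1=0$ and $R_0G_1=B_0G_0$ give $DG_0=0$, and $G_0\neq0$.

Conversely, if $D=0$, set $G_0=1$, $G_1=B_0/R_0$ and $G_n=P_nG_{n-1}/X_n$ for $n\geq2$. This solves \eqref{rec} and decays, as $P_n/X_n\to\kappa$.

For the last claim, repeat the first argument modulo $\varepsilon^2$. This is possible because $\partial_\lambda(R_n/X_{n+1})\to0$ by Cauchy's estimate.
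\end{proof}

In both applications, $G_n$ are the Taylor coefficients at $0$ of the solution of a transformed equation. The transformation is holomorphic in $\lambda$ and preserves $[0,1]$, and the only singular points in the disc of radius $1/|\kappa|$ are $0$ and $1$. So analyticity on $[0,1]$ is equivalent to exponential decay of the coefficients. Thus the eigenvalues are the zeros of $D$, and simple zeros are simple eigenvalues.

\subsection{Spectral Analysis for $d\geq8$}
The constants satisfy
\begin{equation}\label{ident}
d=5(c-b)+6,\qquad b^2+4bc+2b=2c^2+2c.
\end{equation}
For $d\geq8$ one has $d-1\leq15b\leq6(d-6)$ and $15b>2d-7$, which give
\begin{equation}\label{ineq}
c>1,\qquad \tfrac14(c+1)\leq b\leq\tfrac23c,\qquad d\leq3c+5\leq8c.
\end{equation}
The substitution $g=(c+y)^{-3}G$ turns $\mc L_{\ell,\lambda}g=0$ into
\begin{multline*}
(c+y)\big[4y(1-y)G''+(4\gamma-(4\nu+14)y)G'-(\nu+2)(\nu+3)G\big]\\
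-24y(1-y)G'+\big[48(c+1)-24b-12\gamma+(12\nu-6)y\big]G=0 .
\end{multline*}
With $\mu:=2n+\nu$, the Taylor coefficients of $G$ obey \eqref{rec} with $\kappa=-1/c$ and
\begin{gather*}
R_n=4c(n+1)(n+\gamma),\qquad P_{n+1}=-(\mu-4)(\mu-3),\\
B_n=c\nu^2+(4n+5)c\nu+4(c-1)n^2+16n-12(c+1)+(10n-6)b+4(3-n)\ell .
\end{gather*}
In particular,
\begin{align*}
B_0&=c(\nu^2+5\nu-12)-12-6b+12\ell,& B_1&=c(\nu^2+9\nu-8)+4b+8\ell,\\
B_2&=c(\nu^2+13\nu+4)+4+14b+4\ell,& B_3&=c(\nu^2+17\nu+24)+24b.
\end{align*}

We write $\nu=\sigma+is$ and assume $\sigma\geq\ell$ throughout. Let $p$ be a real quadratic polynomial with leading terms $c\nu^2+c\beta\nu$, and let $\nu_0\leq\sigma$ be real with $\nu_0\neq\nu$. Then
\begin{gather}
\Re\frac{p(\nu)}{\nu-\nu_0}=\frac{p(\sigma)(\sigma-\nu_0)+c(\sigma+\nu_0+\beta)s^2}{|\nu-\nu_0|^2},\label{q1}\\
\Re\frac{p(\nu)}{\nu-\nu_0}\geq c(\sigma+\nu_0+\beta)\quad\text{if }p(\nu_0)\geq0.\label{q2}
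\end{gather}
The second statement follows by polynomial division.

\begin{lemma}\label{tail}
If $n\geq1$ and $2n+\sigma\geq5$, there is $\theta_n\in[0,1]$ such that $M_n:=\mu-4-\theta_n\neq0$ and
\[
\Re(X_n/M_n)\geq\Re(B_n/M_n)>0.
\]
\end{lemma}
\begin{proof}
First, $B_n(\sigma)>0$. For $n=1,2$ this is visible, since then $\sigma\geq1$. For $n\geq3$ it follows from $4nc\sigma\geq4n\ell$ and
\[
4(c-1)n^2+16n-12(c+1)=(c-1)(4n^2-12)+16n-24>0.
\]
By \eqref{q1}, $\Re(B_n/M_n)>0$ for every $\theta_n\in[0,1]$ with $M_n\neq0$.

For large $n$ we have $\Re(X_n/(\mu-4))>0$, because $X_n/R_n\to1$. We argue by downward induction from such an index, assuming $\Re(X_{n+1}/M_{n+1})>0$. It suffices to choose $\theta_n$ such that $(\mu-4)(\mu-3)/(M_nM_{n+1})>0$, since
\[
\frac{X_n}{M_n}=\frac{B_n}{M_n}+R_n\frac{(\mu-4)(\mu-3)}{M_nM_{n+1}}\cdot\frac{M_{n+1}}{X_{n+1}} .
\]
For $s=0$ take $\theta_n=0$. By conjugation it remains to consider $s>0$. The function $\psi(j):=\arg(\mu-j)$ is increasing and convex for $j\leq5$, and $M_{n+1}=\mu-2-\theta_{n+1}$. Therefore
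\[
\psi(4)\leq\psi(4)+\psi(3)-\psi(2+\theta_{n+1})\leq\psi(4)+\psi(3)-\psi(2)\leq\psi(5).
\]
So the second expression equals $\psi(4+\theta_n)$ for some $\theta_n\in[0,1]$, as required.
\end{proof}

For $n=3$ we have $M_3=\nu-\nu_0$ with $\nu_0\in[-2,-1]$, and $B_3(\nu_0)\geq24b-6c>0$. Lemma \ref{tail} and \eqref{q2} give $|X_3|\geq c(\sigma+15)|\nu+1|$. Also $|B_2|\geq c(\sigma+13)|\nu|$ by \eqref{q2}. Since $R_2=6c(d+2\ell+4)\leq6c^2(12+2\sigma)$,
\begin{equation}\label{X2}
|X_2-B_2|=\frac{R_2|\nu||\nu+1|}{|X_3|}\leq\frac{6c(12+2\sigma)}{\sigma+15}|\nu|\leq\frac25c(\sigma+13)|\nu|\leq\frac25|B_2| .
\end{equation}
As $B_2$ has positive coefficients, it does not vanish for $\sigma\geq0$. Hence $X_2\neq0$, and Lemma \ref{pincherle} applies in the whole half-plane $\sigma\geq\ell$.

We have
\[
D=B_0B_1+R_0(\nu-4)(\nu-3)+R_1(\nu-1)(\nu-2)B_0/X_2 .
\]
By \eqref{ident}, the quartic $B_0B_1+R_0(\nu-4)(\nu-3)$ takes the values $96\ell(\ell-1)$ at $\nu=1$ and $96(\ell-1)(\ell+2c)$ at $\nu=2$. Dividing it by $(\nu-1)(\nu-2)$ with remainder, we find the key identity
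\begin{equation}\label{key}
\frac Dc=(\nu-1)(\nu-2)H+96(\ell-1)\Big(2(\nu-1)+\frac\ell c\Big),
\end{equation}
where
\[
H:=q+4(d+2\ell+2)\frac{B_0}{X_2},\qquad q:=c(\nu^2+17\nu+84)-12b+24\ell .
\]

\begin{proof}[Proof of Proposition \ref{spec} for $d\geq8$]
\textit{Case 1: $\ell=0$.} Here $D=c(\nu-1)F$ with $F:=(\nu-2)H-192$. Put $k_0:=12(c+1)+6b$ and $k_2:=4(c+1)+14b$. On the imaginary axis,
\[
|B_0|^2=k_0^2+(25c^2+2ck_0)s^2+c^2s^4,\qquad |B_2|^2=k_2^2+(169c^2-2ck_2)s^2+c^2s^4 .
\]
By \eqref{ineq}, $k_0\leq\frac95k_2$, $k_0\leq28c$ and $k_2\leq18c$. So $|B_0/B_2|\leq\frac95$ on the axis and, by the maximum principle, for $\sigma\geq0$. With \eqref{X2} this yields $|H-q|\leq12(d+2)\leq36c+84$.

For $\nu=is$ we have $\Re[(2-\nu)q]=2q(0)+15cs^2\geq152c+15cs^2$. Hence
\[
\Re[(2-\nu)q+192]\geq15c|2-\nu|^2+92c+192\geq\sqrt{5520c^2+11520c}\;|2-\nu|>(36c+84)|2-\nu| .
\]
Deform $-F$ linearly into $(2-\nu)q+192$, and then into $(2-\nu)q$. During the deformation there are no zeros on the imaginary axis, nor in the right half-plane outside a fixed disc. Since $q$ has positive coefficients, $F$ has exactly one zero $\lambda_*$ with $\sigma\geq0$, counted with multiplicity. As $F(2)=-192$ and $F(\sigma)\to\infty$, it is real and exceeds $2$.

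For real $\nu\geq0$, \eqref{X2} gives $X_2>0$. Since $B_0(4)>0$, we get $H(4)>q(4)\geq160$, so $F(4)>0$ and $\lambda_*<4$. Thus $\lambda_*<d-5$ for $d\geq9$. For $d=8$ we have $1<c<1.02$ and $b>0.6$. Then $B_0(3)=12(c-1)-6b<0$, so $H(3)<144c<192$ and $\lambda_*>3$.

\smallskip
\textit{Case 2: $\ell\in\{1,2\}$.} We have $B_2-B_0=8c(\nu-\nu_0)$ with $-6<\nu_0<0$. The polynomial $\frac12(B_2+B_0)=c(\nu^2+9\nu)-4c-4+4b+8\ell$ is positive at $\sigma$. By \eqref{q1}, $(B_2+B_0)/(B_2-B_0)$ has positive real part, that is, $|B_0|<|B_2|$. So \eqref{X2} gives
\[
|H-q|\leq\tfrac{20}3(3c+7+2\ell).
\]
Furthermore, $|q(\nu)|^2=q(\sigma)^2+(q'(\sigma)^2-2cq(\sigma))s^2+c^2s^4$, and the middle coefficient equals $c^2(2\sigma^2+34\sigma+121)+24bc-48c\ell>0$. Hence
\[
|q(\nu)|\geq q(\sigma)\geq c(\sigma^2+17\sigma+76)+24\ell .
\]
For $\ell=1$ we obtain $|H|\geq(94c+24)-(20c+60)>0$. By \eqref{key}, $D$ has only the two simple zeros $\nu=1,2$, i.e., $\lambda=0,1$.

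For $\ell=2$ we have $|H-q|\leq20c+74$ and $|H|\geq94c-26\geq68$. A zero of $D$ would satisfy
\begin{equation}\label{l2}
(\nu-2)H=-192\Big(1+\frac1{c(\nu-1)}\Big).
\end{equation}
If $|s|\geq4$, the left-hand side has modulus at least $272$ and the right-hand side at most $240$. If $|s|\leq4$, then $\Re q\geq c(\sigma^2+17\sigma+60)+48$ and $|\Im q|\leq4c(2\sigma+17)$. Consequently,
\[
\sqrt8\Re H-|\Im H|\geq\sqrt8\Re q-|\Im q|-3|H-q|\geq2.8(98c+48)-84c-3(20c+74)>0.
\]
So $|\arg H|<\arccos\frac13$, and the left-hand side of \eqref{l2} is zero or has $|\arg|<\pi-\arcsin\frac13$. But the bracket on the right lies in the closed disc with center $\frac32$ and radius $\frac12$. It is therefore non-zero and has $|\arg|\leq\arcsin\frac13$. Thus \eqref{l2} is impossible.

\smallskip
\textit{Case 3: $\ell\geq3$.} Now Lemma \ref{tail} applies to $n=1$, with $M_1=\nu-\nu_0$, $\nu_0\in[2,3]$ and $B_1(\nu_0)>0$. So $X_1\neq0$ and $|X_1|\geq c(\sigma+11)|\nu-3|$. Therefore
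\[
\Big|\frac D{X_1}-B_0\Big|=\frac{R_0|\nu-4||\nu-3|}{|X_1|}\leq\frac{2(d+2\ell)}{\sigma+11}|\nu-4|\leq4c|\nu-4|\leq8c\,|\nu-\tfrac52| .
\]
Since $B_0(\frac52)>0$, \eqref{q2} gives $|B_0|\geq\frac{21}2c|\nu-\frac52|$. Hence $D\neq0$.
\end{proof}

\subsection{Spectral Analysis for $d=7$}
Here $c=\frac35$ and $b=\frac25$. The pole $y=-c$ lies in the unit disc, so a different expansion is needed.

\begin{proof}[Proof of Proposition \ref{spec} for $d=7$]
\textit{Step 1: $\ell=0$.} It is shown in \cite[Proposition 3.3 and its proof]{CDGMS} that the $0$-eigenvalues with $\Re\lambda\geq0$ are $1$ and $\lambda_*=4$, with $g=(7-15y)(3+5y)^{-3}$ and $g=(3+5y)^{-3}$. To see that they are simple, multiply \eqref{jordan} by $y^{5/2}(1-y)^{\lambda-1}g$ and integrate by parts. This gives
\[
\int_0^1y^{5/2}(1-y)^{\lambda-1}g\,\big(4yg'+(2\lambda+5)g\big)\,dy=0 .
\]
However, the integral equals $2g(1)^2>0$ for $\lambda=1$, and $6\int_0^1y^{5/2}(1-y)^2g^2\,dy>0$ for $\lambda=4$.

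\smallskip
\textit{Step 2: The tail for $\ell\geq1$.} Put $p:=\frac{\nu+3}2$ and $g(y)=(c+y)^{-p}G\big(\frac{8y}{3+5y}\big)$. The equation for $G$ has the singular points $0,1,\frac85,\infty$. With $m:=n+p$ and $N:=n+\frac{\ell-1}2$, the Taylor coefficients obey \eqref{rec} with $\kappa=\frac58$ and
\begin{gather*}
R_n=\tfrac85(n+1)(n+\ell+\tfrac72),\qquad P_{n+1}=(m-3)(m+4),\\
B_n=\tfrac35(m^2-9)+(N+4)(m-3)+(N+\tfrac15)(m+3).
\end{gather*}
For $\Re\lambda\geq0$ we have $\Re m\geq N+2$. Also $R_n\leq\frac85(N+1)(N+\frac92)$. Set $W_n:=R_n(m+4)/X_{n+1}$, $\zeta:=\frac{m+3}{m-3}$ and $r:=|\zeta|$. Then
\begin{equation}\label{Z}
\frac{X_n}{m-3}=\tfrac35(m+3)+N+4-W_n+(N+\tfrac15)\zeta,\qquad W_{n-1}=R_{n-1}\zeta\,\frac{m-3}{X_n}.
\end{equation}
For $N\geq2$ we have $r\geq1$ and
\begin{equation}\label{zeta}
\Re\zeta=\frac{1+r^2}2-\frac{3(r^2-1)}{2\Re m}\geq\frac{N+5+(N-1)r^2}{2(N+2)} .
\end{equation}
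We claim that
\begin{equation}\label{claim}
\Re W_n\leq\tfrac75(N+\tfrac92)\qquad\text{whenever }N\geq2 .
\end{equation}
This holds for large $n$, since $W_n/n\to1$. If it holds at an index with $N\geq2$, then \eqref{Z} gives
\[
\Re\frac{X_n}{m-3}\geq h_N:=\frac{2N+7}{10}+(N+\tfrac15)\Re\zeta>0 .
\]
So $X_n\neq0$, and $(m-3)/X_n$ lies in the disc with diameter $[0,1/h_N]$. Hence
\begin{equation}\label{W}
\Re W_{n-1}\leq R_{n-1}\frac{r+\Re\zeta}{2h_N},\qquad |W_{n-1}|\leq R_{n-1}\frac r{h_N}.
\end{equation}
To close the downward induction we need $(r+\Re\zeta)/(2h_N)\leq7/(8N)$ for $N\geq3$, that is, $40Nr\leq14N+49+(30N+14)\Re\zeta$. By \eqref{zeta}, this follows from
\[
80N(N+2)r\leq(58N^2+318N+266)+(30N^2-16N-14)r^2 .
\]
The latter holds for all $r$. Indeed, the product of the two brackets minus $1600N^2(N+2)^2$ is
\[
140N^4+2212N^3-4320N^2-8708N-3724,
\]
which equals $2336$ at $N=3$ and is increasing after division by $N^3$. This proves \eqref{claim}. In particular, Lemma \ref{pincherle} applies. We also record
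\begin{equation}\label{h}
h_2\geq\tfrac{11}{40}(r^2+11)\geq1.8\,r,\qquad h_{5/2}\geq\tfrac1{20}(9r^2+69)\geq2.49\,r .
\end{equation}

\smallskip
\textit{Step 3: $\ell\geq3$.} Here $X_1\neq0$ and $D=X_0X_1$. For $\ell\geq5$, Step 2 gives $X_0\neq0$. For $\ell=3,4$ we have $R_0=10.4$ and $R_0=12$, so $|W_0|<6$ by \eqref{W} and \eqref{h}. At $n=0$ we have $\Re m\geq3$ and $N\geq1$. If $m\neq3$, \eqref{Z} gives $\Re\frac{X_0}{m-3}\geq3.6+5-6>0$. If $m=3$, then $X_0=B_0>0$. So $D\neq0$.

\smallskip
\textit{Step 4: $\ell=2$.} Now $R_1=20.8$, so $|W_1|\leq8.4$ by \eqref{W} and \eqref{h}. Inserting $X_1=B_1-(p-2)W_1$, we find $400D=A-10W_1A_1$, where
\[
A=9\lambda^4+588\lambda^3+9410\lambda^2+15156\lambda+11125,\qquad A_1=(\lambda+1)(3\lambda^2+82\lambda-1).
\]
The zeros of $A$ lie in the open left half-plane by the Routh--Hurwitz criterion, because $588\cdot9410\cdot15156>9\cdot15156^2+588^2\cdot11125$. For $\lambda=is$,
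\[
|A|^2-84^2|A_1|^2=81s^8+112860s^6+23374510s^4-27162100s^2+123758569>0,
\]
since the last three terms form a quadratic in $s^2$ with negative discriminant. By the maximum principle, $84|A_1|<|A|$ for $\Re\lambda\geq0$. So $D\neq0$.

\smallskip
\textit{Step 5: $\ell=1$.} The relevant half-plane is $\Re p\geq2$. We have $B_0=\frac35(p^2+7p-28)$ and
\[
D=(p-2)B_0J,\qquad J:=\frac{3p+43}5-\frac{24}5\,\frac{p-6}{p^2+7p-28}-W_1 .
\]
Here $W_1$ is holomorphic and bounded, by \eqref{W} and \eqref{h}. On the line $p=2+is$ we have $r^2=\frac{49+s^2}{1+s^2}$ and $\Re\zeta=\frac{7+r^2}8$ at $n=2$. Since $R_1=17.6$, \eqref{W} gives
\[
\Re W_1\leq4+4\,\frac{8r-4}{r^2+11},\qquad \Re J\geq9.8-\frac{192+72s^2}{100+141s^2}-\Re W_1 .
\]
If $s^2\leq\frac13$, then $r\geq6$, so $\Re W_1\leq\frac{364}{47}<7.8$ and $\Re J>9.8-1.92-7.8>0$. For all $r$ we have $\frac{8r-4}{r^2+11}\leq\frac{21}{20}$. So if $s^2\geq\frac13$, then $\Re J\geq9.8-1.5-8.2>0$.

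On large semicircles, $J=\frac35p+O(1)$. Thus $J$ omits $(-\infty,0]$ on the boundary of a large half-disc, and it has as many zeros as poles in $\Re p>2$. Its only pole there is simple and is the positive zero of $B_0$. Hence $D$ has exactly two zeros in $\Re p\geq2$, counted with multiplicity. They must be the symmetry eigenvalues $\lambda=0,1$.
\end{proof}

\subsection{Decay of the Linearized Flow}
Let $\mb S$ be the semigroup generated by $\mb L$. Let $\mb P$ be the Riesz projection for the spectrum in $\{\Re\lambda\geq0\}$, which exists by \eqref{free} and Lemma \ref{qc}.

\begin{proposition}\label{lin}
The range of $\mb P$ has dimension $2d+2$. A basis consists of the derivatives of $u^*_{T,x_0,a}[0]$ with respect to $(T,x_0,a)$ at $(1,0,0)$, together with a real radial eigenfunction $\mb f_*\in C^\infty(\R^d)^2$ for $\lambda_*$. Moreover, $\|\mb S(\tau)(\mb I-\mb P)\|\lesssim e^{-\omega_1\tau}$ for some $\omega_1>0$.
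\end{proposition}
\begin{proof}
Let $\Re\lambda\geq0$ and $(\mb L-\lambda)\mb f=\mb h$ with $\mb h$ smooth. Then $\mb f=(\lambda-\mb L_0)^{-1}(\mb L'\mb f-\mb h)$. The operator $\mb L'$ gains one derivative, and the free resolvent preserves each $\mc H^j(\B_R)$, $j\geq k$, by \eqref{free}. So $\mb f$ is smooth, and by induction so are all generalized eigenfunctions.

An eigenfunction is determined by its first component. The spherical harmonic components of the latter have the form $Y_\ell(\xi)g(|\xi|^2)$, with $g$ smooth and $\mc L_{\ell,\lambda}g=0$ on $[0,R^2]$. A Jordan chain would give a solution of \eqref{jordan}. Finally, smooth solutions on $[0,1]$ have unique analytic extensions to $[0,\infty)$. The claims now follow from Proposition \ref{spec} and Lemma \ref{qc}.
\end{proof}

\section{Nonlinear Stability Analysis}\label{sec:nl}
From now on we work with real-valued functions. Let $\mb Y$ be $\mb f_*$ multiplied by a radial cutoff that equals $1$ on $\B_{R+1}$. Fix $0<\omega<\min\{1,\omega_1\}$; in Section \ref{sec:ext} we shall require $\omega$ to be small. With $\mb p:=(\alpha,T,x_0,a)$ and $\mb p_0:=(0,1,0,0)$, the data \eqref{data} correspond to
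\[
\Phi(0)=\Upsilon(\mb f,\mb p):=\mc R_{T,x_0}\big(u^*_{1,0,0}[0]-u^*_{T,x_0,a}[0]+\mb f+\alpha\mb Y\big),
\]
where $\mc R_{T,x_0}\mb g:=(T^2g_1(x_0+T\cdot),T^3g_2(x_0+T\cdot))$.

\begin{proposition}\label{nl}
There is a $C^1$ map $\mb f\mapsto\mb p(\mb f)$, defined near $0$ in $\mc H^{k+1}(\B_{R+1})$, such that the solution of \eqref{evol} with $\Phi(0)=\Upsilon(\mb f,\mb p(\mb f))$ is global and
\[
|\mb p(\mb f)-\mb p_0|+\sup_{\tau\geq0}e^{\omega\tau}\|\Phi(\tau)\|_{\mc H}\lesssim\|\mb f\|_{\mc H^{k+1}(\B_{R+1})} .
\]
Conversely, suppose the solution with data $\Upsilon(\mb f,\mb p)$ is global, and $\|\mb f\|$, $|\mb p-\mb p_0|$ and $\sup_\tau e^{\omega\tau}\|\phi_1(\tau)\|_{L^\infty}$ are sufficiently small. Then $\mb p=\mb p(\mb f)$.
\end{proposition}
\begin{proof}
Let $\mc Z$ be the space of $\Phi\in C([0,\infty),\mc H)$ with finite norm $\sup_\tau e^{\omega\tau}\|\Phi(\tau)\|$. Since $H^k(\B_R)$ is an algebra, $\mb N$ is smooth on $\R^d\times\mc Z$, and $\|\mb N(a,\Phi)\|\lesssim(|a|+\|\Phi\|)\|\Phi\|$ for small $a$. On $\range\mb P$, the operator $\mb L$ is diagonalizable with non-negative eigenvalues. Hence $\Phi\in\mc Z$ is a mild solution of \eqref{evol} with data $\Phi_0$ if and only if
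\begin{multline}\label{LP}
\Phi(\tau)=\mb S(\tau)(\mb I-\mb P)\Phi_0+\int_0^\tau\mb S(\tau-\tau')(\mb I-\mb P)\mb N(a,\Phi(\tau'))\,d\tau'\\
-\int_\tau^\infty e^{(\tau-\tau')\mb L}\mb P\mb N(a,\Phi(\tau'))\,d\tau'
\end{multline}
and
\[
\mb C:=\mb P\Phi_0+\int_0^\infty e^{-\tau'\mb L}\mb P\mb N(a,\Phi(\tau'))\,d\tau'=0 .
\]
By Proposition \ref{lin} and the implicit function theorem, \eqref{LP} has a unique small solution for small $(a,\Phi_0)$. It depends smoothly on $(a,\Phi_0)$, and $\|\Phi\|_{\mc Z}\lesssim\|\Phi_0\|$. So $\mb C$ becomes a smooth function with
\[
\mb C(a,\Phi_0)=\mb P\Phi_0+O\big((|a|+\|\Phi_0\|)\|\Phi_0\|\big).
\]
The map $\Upsilon$ is $C^1$ with values in $\mc H$, because $\mb f$ has one more derivative, and $\Upsilon(0,\mb p_0)=0$. By Proposition \ref{lin}, $\partial_{\mb p}\Upsilon(0,\mb p_0)$ is an isomorphism from $\R^{2d+2}$ onto $\range\mb P$. Therefore $\mb C(a,\Upsilon(\mb f,\mb p))=0$ has a locally unique $C^1$ solution $\mb p(\mb f)$. This proves the first claim.

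For the converse it suffices to show that $\|\Phi\|_{\mc Z}$ is small. Moser's inequality and interpolation give, for every $\eta>0$,
\[
\|2U_a\phi_1+\phi_1^2\|_{H^{k-1}}\lesssim\|\phi_1\|_{H^{k-1}}\leq\eta\|\Phi\|_{\mc H}+C_\eta\|\phi_1\|_{L^\infty}.
\]
Duhamel's formula for $\mb S_0$, \eqref{free} and Gr\"onwall's inequality then yield $\|\Phi\|_{\mc Z}\lesssim\|\Phi_0\|+\sup_\tau e^{\omega\tau}\|\phi_1(\tau)\|_{L^\infty}$.
\end{proof}

\section{Evolution Beyond the Light Cone}\label{sec:ext}
Let $k=d+1$, let $\epsilon:=\|\mb f\|_{\mc D}$ be small, and choose the parameters as in Proposition \ref{nl}. We move $(T,x_0)$ to the origin. The data are then posed at $t=-T$, and $w:=u-u_a^*$ has to solve
\begin{equation}\label{weq}
\Box w=2u_a^*w+w^2 .
\end{equation}
So far $w$ is defined for $-T\leq t<0$ and $|x|<40|t|$.

\subsection{The Exterior Region}
\begin{lemma}\label{ext}
The solution extends to a solution $w_e$ on $\mc W:=\{-T\leq t<\frac34|x|\}$ with $|w_e|\lesssim\epsilon\varrho^{-2}\m(\varrho)$. For all $t$, all $\rho>0$ and all spacetime derivatives of order $|\beta|\leq d+1$,
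\[
\|\partial^\beta w_e(t,\cdot)\|_{L^2(\{x:\,(t,x)\in\mc W,\ \rho<\varrho<2\rho\})}\lesssim\epsilon\rho^{\frac d2-2-|\beta|}\m(\rho).
\]
\end{lemma}
\begin{proof}
For $t\leq-|x|/20$ this follows from Proposition \ref{nl}, using the equation to express higher time derivatives. For $\rho>0$, put $t_\rho:=-\min\{\rho,T\}$ and
\[
D_\rho:=\{t\geq t_\rho,\ 2\rho+(t-t_\rho)<|x|<40\rho-(t-t_\rho)\}.
\]
The rescaling $w\mapsto\rho^2w(\rho\,\cdot)$ preserves \eqref{weq}. It maps $D_\rho$ into a fixed compact set on which $u_a^*$ is smooth. The rescaled data on the annulus $2<|x|<40$ are $O(\epsilon\,\m(\rho))$ in $\mc H^k$. For $\rho\leq T$ this is Proposition \ref{nl}. For $\rho>T$ it follows from the definition of $\mc D$, the homogeneity of $u_a^*$, and $|\mb p-\mb p_0|\lesssim\epsilon$.

Extend these data to $\R^d$ and cut off $u_a^*$ near $x=0$. The standard energy estimate and a contraction argument give a solution on the whole rescaled domain that is $O(\epsilon\,\m(\rho))$ in $\mc H^k$ on each time slice. The bounds are uniform in $\rho$. By uniqueness in backward light cones, these solutions agree with the one already constructed and, consequently, with each other.

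Finally, a point of $\mc W$ with $t\geq-|x|/20$ lies in $D_\rho$ for all $\rho\in[|x|/20,|x|/15]$. So the remaining part of each dyadic piece of $\mc W$ is covered by boundedly many $D_\rho$ of comparable scale. The estimates follow from this, the equation, and Sobolev embedding.
\end{proof}

\subsection{The Linearized Flow After the Blowup}
Let $\mc K:=\{t>0,\ |x|\leq2t\}$. Let $\Gamma$ range over the vector fields $t\partial_t+x\cdot\nabla$, $t\partial_j+x_j\partial_t$ and $x_i\partial_j-x_j\partial_i$. We define
\begin{align*}
\|z\|_{\mc X^j}&:=\operatorname*{ess\,sup}_{t>0}\frac{t^{2-d/2}}{\m(t)}\sum_{|\beta|\leq j}\Big(\|\Gamma^\beta z(t)\|_{L^2(\B_{2t})}+t\|\partial\Gamma^\beta z(t)\|_{L^2(\B_{2t})}\Big),\\
\|F\|_{\mc Y^j}&:=\operatorname*{ess\,sup}_{t>0}\frac{t^{4-d/2}}{\m(t)}\sum_{|\beta|\leq j}\|\Gamma^\beta F(t)\|_{L^2(\B_{2t})} .
\end{align*}
The spaces $\mc X^j$ and $\mc Y^j$ consist of the functions on $\{t>0\}$ that are supported in $\mc K$, have these distributional derivatives, and have finite norm. We extend them by zero to $t\leq0$.

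Away from $|x|=t$, every $\partial_\mu$ is a smooth combination of the $\Gamma$. Near $|x|=t$ we can use the embedding $H^1_rH^n(\mathbb S^{d-1})\subset L^\infty$ with $n=\lceil d/2\rceil$. By scaling,
\begin{equation}\label{sob}
\|\Gamma^\beta z(t)\|_{L^\infty(\B_{2t})}\lesssim t^{-2}\m(t)\|z\|_{\mc X^d}\qquad\text{for }|\beta|\leq\lfloor d/2\rfloor .
\end{equation}
The same embeddings give local H\"older bounds in $x$, so elements of $\mc X^d$ are continuous for $t>0$. By the Leibniz rule and \eqref{sob},
\begin{equation}\label{alg}
\|z_1z_2\|_{\mc Y^d}\lesssim\|z_1\|_{\mc X^d}\|z_2\|_{\mc X^d}.
\end{equation}
Neither inequality uses the support condition.

\begin{lemma}\label{fwd}
Let $\omega\geq0$ be sufficiently small and $j\in\N_0$. For every $F\in\mc Y^j$ there is a unique $z=:\mc GF\in\mc X^j$ with $(\Box-2u^*)z=F$ for $t>0$, and $\|z\|_{\mc X^j}\lesssim_j\|F\|_{\mc Y^j}$.
\end{lemma}
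\begin{proof}
\textit{Step 1: The free equation.} Let $E$ be the forward fundamental solution of $\Box$. Since $d>6$, the energy inequality gives
\[
\|\partial(E*F)(t)\|_{L^2}\lesssim\|F\|_{\mc Y^0}\int_0^t\tilde t^{\,d/2-4}\m(\tilde t)\,d\tilde t\lesssim t^{d/2-3}\m(t)\|F\|_{\mc Y^0}.
\]
As $E*F$ is supported in $\overline{\mc K}$, Poincar\'e's inequality shows that $E*{}$ maps $\mc Y^0$ boundedly into $\mc X^0$.

If $\|z(t)\|_{L^2}\lesssim t^{d/2-2}$ and $z$ is supported in $\mc K$, then $\int_{t<\eta}|z|\lesssim\eta^{d-1}$. Cutting off at $t\simeq\eta$ and letting $\eta\to0$, we see that $\Box z=F\in\mc Y^0$ for $t>0$ implies the same equation on $\R^{1+d}$. Hence $z=E*F$. For the same reason, applying $\Gamma$ to an element of $\mc Y^1$ produces no term at the origin. Convolution with $E$ commutes with the Lorentz fields and, up to a multiple of $E*{}$, with the scaling field. So $E*{}$ maps $\mc Y^j$ boundedly into $\mc X^j$.

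\smallskip
\textit{Step 2: The spectrum.} Use the variables $\tau=\log t$ and $\mb Z(\tau)=(t^2z(t,t\,\cdot),t^3\partial_tz(t,t\,\cdot))$. The phase space consists of the pairs in $H^1(\R^d)\times L^2(\R^d)$ supported in $\overline{\B_2}$, with the energy norm. By conservation of energy, the free semigroup has norm $e^{(3-d/2)\tau}$. The potential is a compact perturbation, so Lemma \ref{qc} applies to the full generator $\mb L^+$.

Let $\varkappa$ be an eigenvalue with $\Re\varkappa\geq0$, so that $t^{\varkappa-2}\phi(x/t)$ solves $\Box z=2u^*z$ for some $\phi\neq0$. Take a non-zero spherical harmonic component $Y_\ell(\xi)g(|\xi|^2)$ of $\phi$. Then $g$ is continuous on $(0,\infty)$ and solves $\mc L_{\ell,-\varkappa}g=0$ for $y\neq1$. It vanishes for $y>4$, hence for $y\geq1$. The indices at $y=1$ are $0$ and $\vartheta:=\frac{d-5}2+\varkappa$, with $\Re\vartheta>0$. So $g=(1-y)^\vartheta\tilde g$ on $(0,1)$, with $\tilde g$ analytic at $1$. Since $\phi\in L^2$, $\tilde g$ is also analytic at $0$. Euler's transformation, which here expresses the conformal inversion, reads
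\begin{equation}\label{euler}
\mc L_{\ell,-\varkappa}\big[(1-y)^\vartheta\tilde g\big]=(1-y)^\vartheta\mc L_{\ell,d-5+\varkappa}\,\tilde g .
\end{equation}
Thus $d-5+\varkappa$ is an $\ell$-eigenvalue with real part at least $2$. By Proposition \ref{spec}, $\varkappa=\lambda_*-(d-5)$. So there is no such eigenvalue for $d\geq9$, and none on the imaginary axis for $d=7,8$.

\smallskip
\textit{Step 3: The solution operator.} Let $\mb P^+$ be the Riesz projection from Lemma \ref{qc}. Set $\mb G(\tau):=e^{\tau\mb L^+}(\mb I-\mb P^+)$ for $\tau>0$ and $\mb G(\tau):=-e^{\tau\mb L^+}\mb P^+$ for $\tau<0$. By Step 2, $\|\mb G(\tau)\|\lesssim e^{-\omega_2|\tau|}$ for some $\omega_2>0$, and the homogeneous equation has no non-trivial solution that is bounded on $\R$. The unique bounded solution with source $F$ is therefore
\[
\mb Z(\tau)=\int_\R\mb G(\tau-\tau')\big(0,\,e^{4\tau'}F(e^{\tau'},e^{\tau'}\cdot)\big)\,d\tau' .
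\]
Since $\m(e^{\tau'})\leq e^{\omega|\tau-\tau'|}\m(e^\tau)$, this proves the lemma for $j=0$ and $\omega<\omega_2$.

On $\mc K$ the coefficients of $\Gamma$ are $O(t)$. So multiplication by $u^*$ maps $\mc X^i$ boundedly into $\mc Y^{i+1}$. The identity $z=E*(2u^*z+F)$ and Step 1 now give the general case by induction.
\end{proof}

\subsection{Proof of the Main Results}
\begin{proof}[Proof of Theorem \ref{main}]
Let $\chi$ be smooth away from the origin and homogeneous of degree $0$, with $\chi=1$ for $t\leq0.6|x|$ and $\chi=0$ for $t\geq0.7|x|$. The function $w=\chi w_e+z$ solves \eqref{weq} provided that
\[
(\Box-2u^*)z=\mc F(z):=2(u_a^*-u^*)z+2\chi w_ez+z^2+F_0,
\]
where $F_0:=(\chi^2-\chi)w_e^2-[\Box,\chi]w_e$ is supported in $\mc K$. By Lemma \ref{ext} and \eqref{alg}, $\|\chi w_e\|_{\mc X^d}+\|F_0\|_{\mc Y^d}\lesssim\epsilon$. Since $|a|\lesssim\epsilon$,
\begin{equation}\label{lip}
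\|\mc F(z)-\mc F(z')\|_{\mc Y^d}\lesssim\big(\epsilon+\|z\|_{\mc X^d}+\|z'\|_{\mc X^d}\big)\|z-z'\|_{\mc X^d}.
\end{equation}
By Lemma \ref{fwd}, $\mc G\mc F$ is a contraction on a ball of radius $O(\epsilon)$ in $\mc X^d$. Let $z$ be its fixed point and put $u:=u_a^*+\chi w_e+z$.

Then $u$ is continuous and solves \eqref{qwe} away from the origin, and it has the prescribed data. Estimate \eqref{est} follows from Lemma \ref{ext} and \eqref{sob}. Since $|u|\lesssim\varrho^{-2}$, we have $u^2\in L^1_{\rm loc}$. Cutting off at $\varrho\simeq\eta$ produces errors $O(\eta^{d-3})$, so $u$ is a weak solution across the origin too.

Away from $|x|=t$, the norm of $\mc X^d$ controls all derivatives of order at most $d+1$. Together with Lemma \ref{ext}, this gives part (2), and shows that $u$ is classical in $\Omega_{T,x_0}$. The backward light cone of any point of $\Omega_{T,x_0}$, truncated at the initial time, is a compact subset of $\Omega_{T,x_0}$. Uniqueness and persistence of smoothness there follow from the usual energy estimates for bounded solutions. Part (3) is the converse statement in Proposition \ref{nl}, for $\delta_1$ small.
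\end{proof}

\begin{proof}[Proof of Theorem \ref{cont}]
(1) Let $\tilde u$ be an admissible continuation and put $v:=\tilde u-u$. Then $v$ is supported in $\{|x|\leq t\}$, $|v|\lesssim t^{-2}$, and
\[
(\Box-2u^*)v=(\tilde u+u-2u^*)v,\qquad |\tilde u+u-2u^*|\lesssim\delta_1t^{-2}\quad\text{on }\mc K.
\]
We use the spaces with $\omega=0$. If $t_1=\infty$, Step 1 in the proof of Lemma \ref{fwd} shows that $v\in\mc X^0$. The lemma then gives $\|v\|_{\mc X^0}\lesssim\delta_1\|v\|_{\mc X^0}$, so $v=0$ for $\delta_1$ small. If $d\geq9$, then $\mb P^+=0$ and the semigroup decays. In this case the formula for $\mb Z(\tau)$ holds for every solution that is bounded as $\tau\to-\infty$, and involves only $\tau'<\tau$. So the same argument applies with all suprema restricted to $t<t_1$.

(2) Let $d\in\{7,8\}$, $\varkappa:=\lambda_*-(d-5)>0$ and $\vartheta:=\frac{d-5}2+\varkappa>1$. We may assume $\omega<\varkappa$. Let $g_*$ be the solution belonging to $(\ell,\lambda)=(0,\lambda_*)$, normalized by $g_*(0)=1$. The function
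\[
z_*:=(t^2-|x|^2)_+^\vartheta\,t^{-2-\lambda_*}g_*(|x|^2/t^2)
\]
is $C^1$ for $t>0$ and homogeneous of degree $\varkappa-2$. By \eqref{euler}, it is a weak solution of $\Box z_*=2u^*z_*$. Let $\psi(t)$ be a cutoff equal to $1$ for $t\leq1$ and to $0$ for $t\geq2$. Each $\Gamma$ maps $t^2-|x|^2$ to a constant multiple of itself, so $\psi z_*\in\mc X^d$.

For small $\beta\in\R$, let $z_\beta$ be the small solution of $z=\beta\psi z_*+\mc G\mc F(z)$. Then $u_\beta:=u_a^*+\chi w_e+z_\beta$ is a weak solution of \eqref{qwe} for $t<1$. It agrees with $u$ for $t<|x|/2$, hence for $t<|x|$ by finite speed of propagation. By \eqref{lip},
\[
\|z_\beta-z_{\beta'}-(\beta-\beta')\psi z_*\|_{\mc X^d}\lesssim(\epsilon+|\beta|+|\beta'|)\,|\beta-\beta'| .
\]
Taking $\beta'=0$ and using \eqref{sob} and $2C\delta\leq\delta_1$, we see that $u_\beta$ is admissible for small $\beta$. Evaluating at $(\frac12,0)$, where $z_*\neq0$, shows that the $u_\beta$ are pairwise distinct.
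\end{proof}

\end{document}
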